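\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Curves up to exponential degree]{Unobstructedness of curves on generic hypersurfaces up to exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $c>0$ such that, on a general Calabi--Yau hypersurface in $\PP^n$, every curve of degree $e\le \exp(cn)$ and genus $g\le e$ is unobstructed. This proves the higher-dimensional form of Clemens' conjecture in that range: rational curves move in smooth families of dimension $n-4$, elliptic curves are rigid, and no curve has genus $2\le g\le e$. The same theorem shows that a unirational parametrization of a general hypersurface of degree $n$ in $\PP^n$ would need polynomials of degree exponential in $n$.
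\end{abstract}

\maketitle

\section{Introduction}

A curve on a generic hypersurface $X\subset\PP^n$ must follow every deformation of $X$. The method of Clemens, Ein and Voisin, as presented in \cite{C2}, turns this fact into a genus bound by means of adjunction. It says nothing about rational curves once $X$ has degree $d=n+1$, since the canonical bundle is then trivial. Yet this is where the expectations are most precise. Clemens \cite{C1} conjectured that a generic quintic threefold carries finitely many rational curves of each degree, all infinitesimally rigid. In $\PP^n$ one expects families of dimension exactly $n-4$ \cite[Conjecture 1.1]{RY2}. In particular, as conjectured by Voisin \cite{V}, rational curves should not sweep out a divisor, and elliptic curves should not cover $X$. Our purpose is to prove these statements for curves whose degree is allowed to grow exponentially with $n$.

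Let $f:C\to X$ be a curve of degree $e$, put $L=f^*\OO(1)$, and let $A_j\subseteq H^0(L^j)$ be the space cut out by forms of degree $j$. If $A_d=H^0(L^d)$ and $L$ is nonspecial, then $f$ is unobstructed by generic smoothness. This equality can fail in many ways when $e>d$, and for $e$ much larger than $d$ there is no hope of listing them. We replace such a list by two estimates.

The first says that $A_d$ fills most of $H^0(L^d)$. This is where the deformations of $X$ enter. The curve satisfies many equations of degree about $\log e$. We hold fixed some of the equations of two of its hyperplane sections. If $A_d$ were small, this would cost so few parameters that the remaining deformations would still contain a space $P\cdot\langle y^b,y^{b-1}z,\dots,z^b\rangle$. Such a space generates a subsheaf of the normal sheaf whose degree is too large. The use of multiples of a single form $P$ goes back to the bundles $P\cdot M^1_{\PP^n}$ of \cite{C2}.

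The second estimate deals with the remaining part of $H^0(L^d)$. An obstruction is a linear functional $\varphi$ on $H^0(L^d)$ which kills $A_d$. So the linear system $A_1$ lies in the hypersurface
\[
\{w\in H^0(L):\varphi(w^d)=0\}.
\]
Because $X$ is smooth, $\varphi$ is not concentrated on a small divisor of $C$. By the first estimate it is concentrated on a divisor of moderate degree. These two facts let us replace the hypersurface by one of much lower degree whose singular locus has high codimension. Such a hypersurface contains too few linear spaces for the resulting curves to lie on a generic $X$.

For the quintic threefold, finiteness has been proved through degree $11$ by Katz, Johnsen--Kleiman and Cotterill (see \cite{Co}). In higher dimension, the results known to us for $d=n+1$ reach degrees $e$ linear in $n$ \cite{F}; Ran \cite{R} constructs individual rigid curves. Bend-and-break gives the expected dimension for all $e$ when $d\le n-2$ \cite{RY1}, but it needs rational curves through a general point. A proof in all degrees was claimed in \cite{W}; later work such as \cite{R} treats Clemens' conjecture as open, and we do not use that claim. Sorting functionals by their support is the division into major and minor arcs of the circle method over function fields, and Lemma \ref{sing} below is a characteristic zero version of a tangent space computation of Sawin \cite{S}.

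We do not prove the conjectures in all degrees. Our constant is also very small, so the theorem has content only for large $n$ and says nothing about the quintic threefold.

\subsection{The formal setting}

We work over $\CC$. Put $S_j=H^0(\OO_{\PP^n}(j))$ and $N=\dim S_d$. Let $X$ be the smooth hypersurface defined by $F\in S_d$, and put
\[
\iota=\max\{n+1-d,\,0\}.
\]

\begin{definition}
A \emph{curve of degree $e$ and genus $g$} on $X$ is a morphism $f:C\to X$, birational onto its image, where $C$ is a smooth connected projective curve of genus $g$ and $L=f^*\OO(1)$ has degree $e$. It is \emph{unobstructed} if $H^1(N_f)=0$, where $N_f=f^*T_X/T_C$.
\end{definition}

The image may have arbitrary singularities. At an unobstructed curve, the moduli space of curves on $X$ is smooth of dimension
\begin{equation}\label{chi}
\chi(N_f)=(n+1-d)e+(n-4)(1-g).
\end{equation}
In particular this number is then non-negative.

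\subsection{The Main Theorem}

Throughout, $\varepsilon=10^{-10}$.

\begin{theorem}\label{MT}
On a general hypersurface of degree $d$ in $\PP^n$, every curve whose degree $e$ and genus $g$ satisfy
\begin{equation}\label{range}
\Bigl(1+\iota+\frac ge\Bigr)(1+\log e)\le\varepsilon n
\end{equation}
is unobstructed.
\end{theorem}

\subsection{Corollaries of the Main Theorem}

\begin{corollary}\label{CY}
Let $X\subset\PP^n$ be a general hypersurface of degree $n+1$, and let $1\le e\le\exp(\varepsilon n/2-1)$.

i) The space of rational curves of degree $e$ on $X$ is smooth of dimension $n-4$ at each of its points. These curves sweep out a locus of codimension at least $2$.

ii) There are only finitely many curves of degree $e$ and genus $1$ on $X$, and each is infinitesimally rigid.

iii) There is no curve of degree $e$ on $X$ with genus $2\le g\le e$.
\end{corollary}

\begin{remark}
The exponent in iii) is optimal up to a factor of order $\log n$. A general one-dimensional linear section of the variety of lines on $X$ has degree $\lambda$ and genus $g\ge2$, both at most $\exp(O(n\log n))$. The ruled surface over it has very ample sections of degree $\lambda+2g+1$, and a general one maps birationally into $X$.
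\end{remark}

\begin{corollary}\label{Fano}
Let $X\subset\PP^n$ be a general hypersurface of degree $d$. If a generically finite rational map $\PP^2\dashrightarrow X$ is given by forms of degree $D$, then
\[
(3+\iota)(3+2\log D)>\varepsilon n.
\]
In particular, for $d=n$, any dominant rational map from a projective space to $X$ is given by forms of degree greater than $\exp(\varepsilon n/8-2)$.
\end{corollary}

The general hypersurface of degree $n$ is expected not to be unirational for large $n$. The earlier restrictions on its rational surfaces \cite{BS,BR} concern morphisms from prescribed surfaces, or rulings of low degree. Corollary \ref{Fano} allows arbitrary base points.

\subsection{Notation and standing assumptions}

Only finitely many pairs $(e,g)$ satisfy \eqref{range}. For each of them, the forms $F$ for which $X$ carries an obstructed curve make up a constructible set defined over $\QQ$. So it suffices to prove Theorem \ref{MT} when \emph{the coefficients of $F$ are algebraically independent over $\QQ$}. We fix such an $F$, and a curve $f$ satisfying \eqref{range}, with image $Y$.

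Let $A_j$ be the image of $S_j\to H^0(L^j)$, and put
\[
h(j)=\dim A_j,\qquad K_j=A_j^\perp\subseteq H^0(L^j)^\vee .
\]
Put $\mathcal N=f^*T_{\PP^n}/T_C$, so that there is an exact sequence
\begin{equation}\label{normal}
0\to N_f\to\mathcal N\overset{dF}{\longrightarrow}L^d\to0 .
\end{equation}
Finally put
\[
\gamma=\lceil 1+\iota+g/e\rceil,\qquad \ell=\lceil\log_2e\rceil+7,\qquad k=\lfloor n/700\rfloor .
\]
By \eqref{range},
\begin{equation}\label{small}
n\ge10^{10},\qquad \gamma\ell\le16\varepsilon n\le10^{-5}k .
\end{equation}

\section{Conditions imposed by a curve which deforms with $X$}

\subsection{Growth results}

We use Castelnuovo's lemma in the following form \cite[Ch.~III, \S\S1--2]{ACGH}. A general hyperplane section of an irreducible nondegenerate curve of degree $\mu$ in $\PP^{q+1}$, $q\ge1$, imposes at least $\min\{\mu,lq+1\}$ conditions on forms of degree $l$.

\begin{lemma}\label{descent}
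Let $Q\in A_J$, $J\ge1$, have reduced divisor $\Delta$. Suppose that $A_a\to H^0(L^a|_\Delta)$ is onto for some $a\ge J$. Then $\dim K_j\le\dim K_{j-J}$ for $j\ge a$, and $\dim K_j\le ae$ for all $j\ge0$.
\end{lemma}

\begin{proof}
For $j\ge a$ the space $A_j$ also surjects onto $H^0(L^j|_\Delta)$. So $H^0(L^j)=A_j+Q\cdot H^0(L^{j-J})$, which gives the first assertion. The second follows because $\dim K_j\le je$ for $j<a$.
\end{proof}

\begin{lemma}\label{growth}
Let $W\subseteq\PP^n$ be an irreducible variety of dimension $c$, with Hilbert function $h_W$. Then $h_W(j)/\binom{j+c}{c}$ is a non-decreasing function of $j\ge0$.
\end{lemma}

\begin{proof}
Write $\beta_c(j)=\binom{j+c}c$. We prove a stronger statement by induction on $c$. Let $W$ be smooth and projective of pure dimension $c$, with a morphism to $\PP^n$ which is generically finite on each component. Then every subspace $U\subseteq H^0(\OO_W(j))$ satisfies
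\begin{equation}\label{gr}
\dim (S_1U)/\beta_c(j+1)\ge\dim U/\beta_c(j).
\end{equation}

This is clear for $c=0$. For $c\ge1$, let $\lambda\in S_1$ be general. By Bertini's theorem the induction hypothesis applies to $W'=\{\lambda=0\}$. Put
\[
G_l=\{w|_{W'}:\ w\in H^0(\OO_W(j-l)),\ \lambda^lw\in U\}.
\]
Since $\OO_W(-1)$ has no sections, $\dim U=\sum_{l=0}^j\dim G_l$.

The elements of $U$ divisible by $\lambda^l$ form a space whose dimension is constant near a general $\lambda$. So, for $\mu\in S_1$, any $\lambda^lw\in U$ extends to a holomorphic family $(\lambda+s\mu)^lw_s\in U$. Its derivative at $s=0$ is $\lambda^{l-1}(l\mu w+\lambda\dot w)$. Hence $S_1G_l\subseteq G_{l-1}$. By induction, $\dim G_l\le\dim G_0\cdot\beta_{c-1}(j-l)/\beta_{c-1}(j)$. Summing over $l$ gives
\[
\dim U\le\dim G_0\cdot\beta_c(j)/\beta_{c-1}(j).
\]
Using the induction hypothesis once more,
\[
\dim S_1U\ge\dim\lambda U+\dim S_1G_0\ge\dim U\,\Bigl(1+\frac{\beta_{c-1}(j+1)}{\beta_c(j)}\Bigr),
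\]
which is \eqref{gr}.
\end{proof}

\subsection{Deformations with prescribed behavior at points}

\begin{lemma}\label{deform}
Let $\Omega\subset\CC$ be an algebraically closed field of transcendence degree $\rho<\infty$ over $\QQ$. Let $\Delta\subset C$ be a finite set such that $f(p)$ has transcendence degree at most $c-1$ over $\Omega$ for each $p\in\Delta$. Then there is a subspace $T\subseteq H^0(\mathcal N)$ such that:

i) $dF(T)$ is a subspace of $A_d$ of codimension at most $\rho$;

ii) for each $p\in\Delta$, the values of $T$ at $p$ span a space of dimension at most $c-1$.
\end{lemma}

\begin{proof}
The data $(F,C,f,\Delta)$ are defined over a finitely generated extension of $\Omega$. So they are the fiber, at an $\Omega$-generic point $b\in B(\CC)$, of a family over a smooth $\Omega$-variety $B$, in which the points of $\Delta$ extend to sections. Let $T$ be the image of the characteristic map $T_{B,b}\to H^0(\mathcal N)$.

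If a tangent vector induces $G\in S_d$ and $v\in T$, then $dF(v)=-G|_C$. The map $B\to S_d$ has image of dimension at least $N-\rho$, so its differential at $b$ has rank at least $N-\rho$. This gives i). The value $v(p)$ is the class of the derivative of the map $B\to\PP^n$ defined by the section through $p$. That map has image of dimension at most $c-1$, which gives ii).
\end{proof}

\subsection{Fixing the equations of a hyperplane section}

For $j\ge1$ let $V_j\subseteq\PP^n$ be the common zero locus of the forms of degree $j$ which vanish on $Y$. Let $c(j)$ be the largest dimension of a component of $V_j$ containing $Y$, and put $\delta(j)=h(j)-h(j-1)$.

\begin{lemma}\label{section}
Let $\Omega'\subset\CC$ be a countable algebraically closed field of definition for $f$. Let $H$ be a hyperplane whose coefficients are algebraically independent over $\Omega'$. Then there is a field $\Omega\subset\CC$, of transcendence degree at most $n\delta(j)$ over $\QQ$, over which each point of $Y\cap H$ has transcendence degree at most $c(j)-1$.
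\end{lemma}

\begin{proof}
The $e$ points of $Y\cap H$ are conjugate over $\kappa=\Omega'(H)$, and each is a generic point of $Y$ over $\Omega'$. So they lie only on those components of $V_j$ which contain $Y$, and $V_j\cap H$ has dimension $c(j)-1$ at each of them.

Let $I\subseteq S_j$ be the space of forms vanishing on $Y\cap H$. It is defined over $\kappa$, and its zero locus lies in $V_j\cap H$. Its codimension is at most $\delta(j)$. By row reduction, $I$ is spanned by forms $\Psi$ each of which is one monomial plus a $\kappa$-linear combination of at most $\delta(j)$ others.

Start with $Z_0=\PP^n$. If some such $\Psi$ does not vanish on $Z_i$, let $Z_{i+1}$ be a $\kappa$-irreducible component of $Z_i\cap\{\Psi=0\}$ containing $Y\cap H$. After at most $n$ steps we reach a variety $Z\subseteq V_j\cap H$. Its geometric components are conjugate, so each passes through a point of $Y\cap H$. Hence $\dim Z\le c(j)-1$.

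Let $\Omega$ be the algebraic closure of the field generated over $\QQ$ by the coefficients of the forms $\Psi$ which were used. By induction on $i$, every geometric component of $Z_i$ is defined over $\Omega$. The lemma follows.
\end{proof}

\begin{lemma}\label{vary}
Let $c=c(j)$, and suppose that $b=2(c+\gamma)-1$ is at most $d$. Then
\[
h(d-b)\le4n(c+\gamma)\,\delta(j).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{section} to two independent generic hyperplanes. They cut out a set $\Delta$ of $2e$ points on $C$, and Lemma \ref{deform} applies to $\Delta$ with $\rho\le2n\delta(j)$. Let $T$ be the resulting space. Choose $y,z\in A_1$ without common zeros.

Suppose that the inequality fails. Then $h(d-b)>(b+1)\rho$. So there are a nonzero $P\in A_{d-b}$ and $v_0,\dots,v_b\in T$ with
\[
dF(v_a)=P\,y^az^{b-a},\qquad a=0,\dots,b.
\]
Let $\mathcal I$ be the image of the map $\OO_C^{b+1}\to\mathcal N/\mathrm{torsion}$ given by the $v_a$, and let $r$ be its rank. The kernel of this map lies in the kernel of $(y^az^{b-a}):\OO_C^{b+1}\to L^b$, which is $(L^{-1})^{\oplus b}$. Therefore
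\begin{equation}\label{lower}
\deg\mathcal I\ge(b+1-r)e.
\end{equation}

Let $\mathcal J$ be the saturation of $\mathcal I$. The bundle $f^*T_{\PP^n}\otimes L^{-1}$ is globally generated of degree $e$, so its subsheaves have degree at most $e$. The preimage of $\mathcal J$ in $f^*T_{\PP^n}$ has rank $r+1$, hence degree at most $(r+2)e$. It is an extension of $\mathcal J$ by the saturation of $T_C$, so $\deg\mathcal J\le(r+2)e+2g-2$. By Lemma \ref{deform}ii), $\mathcal J/\mathcal I$ has length at least $r-c+1$ at each point of $\Delta$. Thus
\[
\deg\mathcal I\le(r+2)e+2g-2-2e(r-c+1)=(2c-r)e+2g-2.
\]
Together with \eqref{lower} this gives $2\gamma e\le2g-2$, contrary to the definition of $\gamma$.
\end{proof}

\subsection{The Hilbert function is nearly maximal}

\begin{theorem}\label{regular}
For every $j\ge0$ we have $\dim K_j\le ke$.
\end{theorem}

\begin{proof}
By the pigeonhole principle there is a $j$ with $\ell<j\le2\ell$ and
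\[
\sqrt{h(j)}-\sqrt{h(j-1)}\le\sqrt{h(2\ell)}/\ell .
\]
Write $c=c(j)$ and $\delta=\delta(j)$. Then
\begin{equation}\label{delta}
\delta\le2\sqrt{h(j)h(2\ell)}/\ell\le2h(2\ell)/\ell.
\end{equation}

A component of $V_j$ containing $Y$ has the same Hilbert function as $Y$ in degrees up to $j$. So Lemma \ref{growth} gives
\[
h(\ell)\ge\binom{\ell+c}{c},\qquad (j+c)\,\delta\ge c\,h(j).
\]
On the other hand $h(\ell)\le\ell e+1<4^\ell/(2\ell+1)\le\binom{2\ell}\ell$, because $2^\ell\ge128e$ and $2^\ell\ge\ell(2\ell+1)$. Hence $c<\ell$. By \eqref{delta},
\[
c\,\delta\le(j+c)\,\delta^2/h(j)\le12h(2\ell)/\ell .
\]
So $(c+\gamma)\delta\le14\gamma h(2\ell)/\ell$. In Lemma \ref{vary} we have $d-b\ge k$ by \eqref{small}, and we conclude that
\begin{equation}\label{linear}
h(k)\le56\,n\gamma\,h(2\ell)/\ell.
\end{equation}

Put $s=\lceil15\sqrt{n\gamma/\ell}\,\rceil$. By \eqref{small}, $2\ell s\le32\sqrt{n\gamma\ell}\le k$. Let $Q\in A_{2\ell}$ be general, with divisor $\Delta$, and put $q=h(2\ell)-2\ge h(2\ell)/2$. Apply Castelnuovo's lemma to the image of $C$ under the linear system $A_{2\ell}$. It shows that the restriction of $A_{2\ell l}$ to $\Delta$ has rank at least $\min\{2\ell e,\,lq+1\}$. This restriction kills $Q\cdot A_{2\ell(l-1)}$. So if $sq+1<2\ell e$, then
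\[
h(k)\ge h(2\ell s)\ge\sum_{l=1}^slq\ge\frac{s^2}4h(2\ell)\ge\frac{225}4\,n\gamma\,h(2\ell)/\ell,
\]
which contradicts \eqref{linear}. Hence $A_{2\ell s}$ surjects onto $H^0(L^{2\ell s}|_\Delta)$, and Lemma \ref{descent} applies.
\end{proof}

\subsection{First reduction}

The pair $(C,L)$ is defined over an algebraically closed field $\Omega_0\subset\CC$ of transcendence degree at most $4g$ over $\QQ$. Let $x_0,\dots,x_n\in H^0(L)$ be the coordinates of $f$. Let $\tau$ be the transcendence degree of $\Omega_1=\Omega_0(x_0,\dots,x_n)$ over $\QQ$. The form $F$ lies in the kernel of $S_d\to A_d$, which is defined over $\Omega_1$ and has dimension $N-h(d)$. Since $F$ has transcendence degree $N$,
\begin{equation}\label{count}
\tau\ge h(d).
\end{equation}

\begin{lemma}\label{genus}
The bundle $L$ is nonspecial, and $g\le1+e/500$.
\end{lemma}

\begin{proof}
By Theorem \ref{regular} and \eqref{count},
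\[
de+1-g-ke\le\tau\le4g+(n+1)h^0(L).
\]
Hence $(n+1)(e-h^0(L))\le(k+6\gamma)e$, and so $h^0(L)\ge e-e/500$. If $L$ were special, Clifford's theorem would give $e\le2$. But then $g=0$, and $L$ is not special. So $h^0(L)=e+1-g$, and the bound on $g$ follows.
\end{proof}

\section{The form attached to an obstruction}

\subsection{Supports}

We say that $\varphi\in H^0(L^j)^\vee$ is \emph{supported} on an effective divisor $D$ if it kills $H^0(L^j(-D))$. For $P\in A_i$ and $\varphi\in K_j$, the functional $P\varphi:w\mapsto\varphi(Pw)$ lies in $K_{j-i}$. If $P\ne0$ and $P\varphi=0$, then $\varphi$ is supported on the divisor of $P$.

\begin{lemma}\label{support}
i) Each $\varphi\in K_d$ is supported on a divisor of degree at most $(2k+1)e$.

ii) If each $\varphi\in K_d$ is supported on a divisor of degree at most $e+1-2g$, then $f$ is unobstructed.
\end{lemma}

\begin{proof}
i) Let $i=2k+1$. By Theorem \ref{regular},
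\[
h(i)\ge ie+1-g-ke>ke\ge\dim K_{d-i}.
\]
So $P\varphi=0$ for some nonzero $P\in A_i$.

ii) The sheaf $\mathcal N$ is a quotient of $L^{\oplus(n+1)}$, so $H^1(\mathcal N)=0$. By \eqref{normal} we must show that any functional $\varphi$ which kills $dF(H^0(\mathcal N))$ is zero. By Lemma \ref{deform} with $\Omega=\overline\QQ$ and $\Delta=\emptyset$, we have $\varphi\in K_d$. So $\varphi$ is supported on some $D$ of degree at most $e+1-2g$, and $H^0(L)\to H^0(L|_D)$ is onto. Since $X$ is smooth, some linear combination $F'$ of the partial derivatives of $F$ vanishes nowhere on $D$. Then
\[
H^0(L^d)=F'\cdot H^0(L)+H^0(L^d(-D)).
\]
The first summand lies in $dF(H^0(\mathcal N))$. So $\varphi$ kills both summands.
\end{proof}

\subsection{The singular locus}

For a form $\Phi$ on a vector space, write $\operatorname{Sing}\Phi$ for the common zero locus of its partial derivatives. The proof of the next lemma follows \cite{S}.

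\begin{lemma}\label{sing}
Suppose that $g\le e/4$. Let $D$ be an effective divisor of degree $m>0$, let $t\ge4m/e$ be an integer, and let $\theta$ be a nowhere vanishing section of $\omega_C\otimes L^{-t-1}(D)|_D$. Define a form on $H^0(L)$ by
\[
\Phi(w)=\sum\nolimits_{p\in D}\operatorname{Res}_p(\theta w^{t+1}).
\]
Then $\operatorname{Sing}\Phi$ has codimension at least $m/t$.
\end{lemma}

\begin{proof}
By Serre duality, $w\in\operatorname{Sing}\Phi$ if and only if $\theta w^t$ is the restriction to $D$ of some
\[
u\in H^0(\omega_C\otimes L^{-1}(D)).
\]
Since $L$ is nonspecial, $u$ is unique, and it is a regular function of $w$. Let $\Sigma$ be a reduced irreducible component of $\operatorname{Sing}\Phi$.

Suppose first that $u=0$ on $\Sigma$. Then each $w\in\Sigma$ vanishes on the divisor $\lceil D/t\rceil$. This imposes at least $\min\{m/t,\,e+1-2g\}=m/t$ conditions.

Otherwise let $w\in\Sigma$ be general, and let $\dot w$ be tangent to $\Sigma$ at $w$. On $D$ we have $u=\theta w^t$ and $\dot u=t\theta w^{t-1}\dot w$. So the section $tu\dot w-w\dot u$ of $\omega_C(D)$ vanishes on $D$; that is, it lies in $H^0(\omega_C)$. Hence, on a subspace of codimension at most $g$ in the tangent space,
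\begin{equation}\label{log}
t\,\dot w/w=\dot u/u.
\end{equation}

Near the general point of $\Sigma$, the distinct zeros $p_\nu$ of $wu$ vary holomorphically, and $w$ and $u$ vanish at $p_\nu$ to constant orders $a_\nu$ and $b_\nu$. So the rational functions $\dot w/w$ and $\dot u/u$ have at most simple poles at the $p_\nu$. In a local coordinate their residues are $-a_\nu\dot p_\nu$ and $-b_\nu\dot p_\nu$. When \eqref{log} holds, $\dot w/w$ can therefore have a pole at $p_\nu$ only if $b_\nu=ta_\nu\ge t$. The section $u$ has $2g-2-e+m\le m$ zeros, so there are at most $m/t\le e/4$ such points. Thus $\dim\Sigma\le g+1+e/4$. The codimension of $\Sigma$ is at least $3e/4-2g\ge e/4\ge m/t$.
\end{proof}

\subsection{A lemma on linear spaces in a hypersurface}

\begin{lemma}\label{planes}
Let $\Phi$ be a form of degree $t+1\ge2$ on a vector space $E$, and suppose that $\operatorname{Sing}\Phi$ has codimension at least $\sigma>0$. Let $c<n$ satisfy $\binom{c+t}t>\sigma$. Then the variety
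\[
Z=\{(x_0,\dots,x_n)\in E^{n+1}:\ \Phi\text{ vanishes on the span of the }x_a\}
\]
has codimension at least $(n-c)\sigma/2$.
\end{lemma}

\begin{proof}
Let $x$ be a generic point of a component of $Z$, over an algebraically closed field of definition. Write $\dim E-r_a$ for the transcendence degree of $x_a$ over $x_0,\dots,x_{a-1}$. The component has codimension $\sum r_a$. It is stable under the connected group $GL(n+1)$, and so under permutations of the $x_a$. This gives $r_0\le r_1\le\dots\le r_n$. It is therefore enough to show that $r_{c+1}\ge\sigma/2$.

Let $\widetilde\Phi$ be the symmetric multilinear form associated to $\Phi$, and let $\rho$ be the rank of
\[
\CC[X_0,\dots,X_c]_t\to E^\vee,\qquad P\mapsto\widetilde\Phi\bigl(P(x_0,\dots,x_c),\,\cdot\,\bigr),
\]
where $P(x_0,\dots,x_c)\in\operatorname{Sym}^tE$. Every functional in the image kills $x_{c+1}$, so $r_{c+1}\ge\rho$.

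We may thus assume that $\rho<\sigma/2$. Then the map has a nonzero kernel. By $GL(c+1)$-invariance and the genericity of $x$, some element of the kernel involves the monomial $X_c^t$. So the image of $X_c^t$ is a combination of the images of at most $\rho$ other monomials $M_\nu$:
\[
\widetilde\Phi\Bigl(x_c^t-\sum\nolimits_\nu\alpha_\nu M_\nu(x_0,\dots,x_c),\,\cdot\,\Bigr)=0 .
\]
Fix $x_0,\dots,x_{c-1}$ and the $\alpha_\nu$, and regard this as a system of equations in $x_c$. Up to a constant, its terms of degree $t$ are the partial derivatives of $\Phi$. So its solution set has dimension at most $\dim\operatorname{Sing}\Phi\le\dim E-\sigma$. Allowing for the parameters $\alpha_\nu$, we get $r_{c+1}\ge r_c\ge\sigma-\rho>\sigma/2$.
\end{proof}

\section{Counting parameters}

We complete the proof of Theorem \ref{MT} by verifying the hypothesis of Lemma \ref{support}ii).

\subsection{Curves of degree less than $400$}

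Here $g\le1$ by Lemma \ref{genus}. Lemma \ref{descent}, with $J=1$ and $a=e$, gives $\dim K_d\le e^2$. Let $r$ be the dimension of the projective span of $Y$. Counting first the subspace $A_1\subseteq H^0(L)$ and then the $x_a\in A_1$, we find
\[
\tau\le4+e^2+(r+1)(n+1).
\]
By \eqref{count},
\[
(n+1)(e-r-1)\le\gamma e+2e^2+4<n+1,
\]
so $e\le r+1$.

If $Y$ is a line, then $K_d=0$. Otherwise $r\ge2$, and by Castelnuovo's lemma a general hyperplane section imposes independent conditions on quadrics. Lemma \ref{descent} then gives
\[
\dim K_j\le\dim K_1=e-g-r\le1-g\qquad(j\ge1).
\]
If $g=1$, then $K_d=0$. If $g=0$, then $\dim A_1>\dim K_{d-1}$. So each $\varphi\in K_d$ is killed by a nonzero element of $A_1$, and is supported on a divisor of degree $e$.

\subsection{Curves of degree at least $400$}

Here $g\le e/200$. The functionals on $H^0(L^d)$ supported on some divisor of degree $e+1-2g$ form a closed set defined over $\Omega_0$, since they are swept out by a vector bundle on a symmetric power of $C$. Suppose that this set does not contain $K_d$.

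Choose $\varphi\in K_d$ generic over $\Omega_1$. By \eqref{count},
\begin{equation}\label{below}
\operatorname{trdeg}_\QQ\Omega_1(\varphi)\ge h(d)+\dim K_d=de+1-g.
\end{equation}
Let $D$ be a divisor of least degree $m$ on which $\varphi$ is supported. By our supposition and Lemma \ref{support}i),
\[
3e/4\le m\le(2k+1)e.
\]
We can write $\varphi(w)=\sum_{p\in D}\operatorname{Res}_p(\theta_0w)$ for a section $\theta_0$ of $\omega_C\otimes L^{-d}(D)|_D$. This section vanishes nowhere, by the minimality of $D$. Put
\[
t=\lceil4m/e\rceil+\ell,\qquad\sigma=m/t.
\]
Then $t\le8k+4+\ell$. Also $e/\sigma\le4+\frac43(\ell+1)\le2\ell$, since $\ell\ge16$. So
\begin{equation}\label{sigma}
t\le\frac n{70},\qquad 12<\frac e{2\ell}\le\sigma\le\frac e4 .
\end{equation}

Choose a linear combination $\lambda$ of the $x_a$, with rational coefficients, which vanishes nowhere on $D$. Put $\theta=\lambda^{d-t-1}\theta_0$. The form of Lemma \ref{sing} is then
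\[
\Phi(w)=\varphi(\lambda^{d-t-1}w^{t+1}).
\]
It vanishes on $A_1$, because $\varphi\in K_d$. By Lemma \ref{sing}, its singular locus has codimension at least $\sigma$. For $c=\lfloor n/2\rfloor$ we have $\binom{c+t}t\ge2^t>\sigma$. So by Lemma \ref{planes}, $(x_0,\dots,x_n)$ lies on a subvariety $Z\subset H^0(L)^{n+1}$ of codimension at least $n\sigma/4$.

The pair $(D,\theta)$, and with it $Z$, is defined over an extension of $\Omega_0$ of transcendence degree at most $2m$. Moreover $D$, $\theta$ and the $x_a$ determine $\varphi$. Hence
\[
\operatorname{trdeg}_\QQ\Omega_1(\varphi)\le4g+2m+(n+1)(e+1-g)-n\sigma/4.
\]
Comparing with \eqref{below}, we obtain
\begin{equation}\label{final}
n\sigma/4\le2m+\iota e+n.
\end{equation}
But by \eqref{sigma} and \eqref{small},
\[
2m=2t\sigma<n\sigma/12,\qquad\iota e\le2\gamma\ell\sigma<n\sigma/12,\qquad n<n\sigma/12 .
\]
This contradicts \eqref{final}, and Theorem \ref{MT} is proved. \qed

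\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{CY}]
Here $\iota=0$, and \eqref{range} holds whenever $g\le e$. So all these curves are unobstructed, and \eqref{chi} gives $h^0(N_f)=(n-4)(1-g)$. This is impossible for $g\ge2$. For $g=1$ the moduli space is smooth, of dimension $0$ and of finite type. For $g=0$ it is smooth of dimension $n-4$, so the curves sweep out a locus of dimension at most $n-3=\dim X-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Fano}]
We may assume that the forms have no common factor. A general plane curve of degree $2D+3$ is smooth, misses the base points, and maps birationally onto its image. It gives a curve on $X$ with
\[
e=D(2D+3)\le5D^2,\qquad g=(D+1)(2D+1)=e+1.
\]
Suppose that $(3+\iota)(3+2\log D)\le\varepsilon n$. Then \eqref{range} holds, so this curve is unobstructed. But \eqref{chi} gives $\chi(N_f)\le(\iota-n+4)e<0$, a contradiction. For the last assertion, restrict the dominant map to a general plane and put $\iota=1$.
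\end{proof}

\end{document}
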